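\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sd}{\mathsf d}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
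\newcommand{\tran}{\mathsf T}

\begin{document}

\title[Fundamental groups of determinantal hypertrees]{The profinite fundamental group and the $2$-torsion\\ of random determinantal hypertrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the two-dimensional determinantal hypertree $T_n$ on $n$ vertices, we find the limit in distribution of the profinite completion of $\pi_1(T_n)$. It is obtained from the random balanced group of Liu and Wood by adjoining square roots of a Poisson number of Haar elements, with explicit mean $\lambda\approx 5.45\cdot10^{-4}$. A limit law was previously known for the Sylow subgroups of $H_1(T_n)$ at odd primes. We deduce the limit law at the prime $2$, jointly with any finite set of other primes. This answers a question of M\'esz\'aros and proves the remaining case of his tightness conjecture. The key step adapts the convex covering method of Cook and Dembo to give regularity and counting lemmas for cochains with values in any finite group.
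\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Cohen--Lenstra problem for hypertrees}

A \emph{hypertree} on the vertex set $[n]$ is a two-dimensional simplicial complex $S$ with complete $1$-skeleton, exactly $m:=\binom{n-1}2$ triangles, and finite homology group $H_1(S)=H_1(S;\Z)$. Kalai \cite{Kal83} showed that
\begin{equation}\label{def:T}
\pr(T_n=S):=n^{-\binom{n-2}{2}}\,|H_1(S)|^2
\end{equation}
defines a probability measure on hypertrees. This measure is determinantal \cite{Lyo09}, and $T_n$ is the two-dimensional analogue of the uniform spanning tree.

The group $H_1(T_n)$ typically has order $\exp(\Theta(n^2))$ \cite{KN22,Mes25b}. Its Sylow subgroups are much smaller. Following the experiments of \cite{KLNP20}, Kahle and Newman \cite{KN22} conjectured that they obey the Cohen--Lenstra law \cite{CL84}: for a prime $p$ and a finite abelian $p$-group $B$,
\begin{equation}\label{CL}
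\pr\big(H_1(T_n)_p\cong B\big)\longrightarrow \frac1{|\Aut B|}\prod_{i\ge1}(1-p^{-i}).
\end{equation}

M\'esz\'aros \cite{Mes24} found an obstruction at $p=2$. For five vertices $x_i$, $i\in\Z/5$, consider the event
\begin{equation}\label{Strip}
\text{Strip:}\qquad\text{the triangles containing an edge $x_ix_{i+1}$ are exactly the five $x_ix_{i+1}x_{i+2}$.}
\end{equation}
These triangles form a M\"obius strip attached to the rest of $T_n$ along its boundary, and the five interior edges support a nontrivial cocycle mod $2$. The event has probability of order $n^{-5}$, so such strips occur with probability bounded away from zero. Using several of them, he showed that \eqref{CL} is false for $p=2$. He conjectured that $H_1(T_n)_p$ is nevertheless tight for every $p$, and asked what the limit law at $2$ should be \cite[Section 1]{Mes24}. The tightness conjecture is restated in \cite{Mes25c}.

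Towards this conjecture, he proved that $\dim H_1(T_n;\mathbb F_p)=o(n^2)$ in probability, first for $p=2$ \cite{Mes25a} and then for all $p$ \cite{Mes25c}. In \cite{Mes26} he studied cocycles of bounded support. Very recently, \eqref{CL} was established for every odd prime in the preprint \cite{Pre26}. To our knowledge, both tightness and the limit law at $p=2$ have remained open.

Here we resolve both by passing to the fundamental group, where the effect of \eqref{Strip} is easy to describe: the core of a M\"obius strip is a square root of its boundary. Theorem \ref{thm:main} shows that, as far as finite quotients can tell, such square roots are the only difference between $\pi_1(T_n)$ and a random group with as many relations as generators.

\subsection{Results for the fundamental group}

Let $\cC$ be a finite set of finite groups. A finite group has \emph{level $\cC$} if it can be obtained from members of $\cC$ by taking subgroups, quotients and finite products. For a group $\pi$, let $\pi^\cC$ be its quotient by the intersection of the kernels of all homomorphisms to groups of level $\cC$. (Homomorphisms from profinite groups are always continuous.) If $\pi$ is finitely generated, then $\pi^\cC$ is finite and has level $\cC$.

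Divide the free profinite group of rank $d$ by $d$ independent Haar relations. Liu and Wood \cite{LW20} proved that as $d\to\infty$ the resulting group converges to a random profinite group $\Pi_0$. That is, for every $\cC$ the group $\Pi_0^\cC$ is almost surely finite, and it is the limit in law of the corresponding level-$\cC$ quotients.

For a group $F$ and $g\in F^k$, put
\[
F[\sqrt g\,]:=\big\langle F,t_1,\dots,t_k \;\big|\; t_1^2=g_1,\dots,t_k^2=g_k\big\rangle .
\]
Let $\Pi_k$ be the profinite group obtained in this way from $\Pi_0$ and $k$ independent Haar elements of it. Equivalently, $\Pi_k^\cC\cong F[\sqrt g\,]^\cC$, where $F=\Pi_0^\cC$ and $g$ is uniform in $F^k$. Finally, let $R\approx0.2032$ be the solution in $(0,1)$ of $R=e^{2R-2}$, and set
\begin{equation}\label{def:lambda}
\lambda:=\frac23\Big(\frac{R^2}{1-R}\Big)^3+\sum_{j\ge5\text{ odd}}\frac2j\Big(\frac R{1-R}\Big)^j\approx 5.45\cdot10^{-4}.
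\end{equation}

\begin{theorem}[Main result]\label{thm:main}
For every finite set $\cC$ of finite groups and every finite group $F$,
\[
\lim_{n\to\infty}\pr\big(\pi_1(T_n)^\cC\cong F\big)=\sum_{k\ge0}e^{-\lambda}\frac{\lambda^k}{k!}\,\pr\big(\Pi_k^\cC\cong F\big).
\]
\end{theorem}

\begin{cor}[Covers and quotients of odd order]
For every $d$, the number of subgroups of index $d$ in $\pi_1(T_n)$ converges in law to a finite random variable. If all members of $\cC$ have odd order, then $\pi_1(T_n)^\cC$ converges in law to $\Pi_0^\cC$.
\end{cor}

\begin{proof}
For the first statement, let $\cC$ consist of the symmetric group on $d$ letters. For the second, each element of a group of odd order has a unique square root, which is a power of that element. Hence $\Pi_k^\cC\cong\Pi_0^\cC$.
\end{proof}

\subsection{Results for homology}

For a set $P$ of primes, write $H_1(T_n)_P$ for the product of the Sylow subgroups at the primes of $P$.

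\begin{theorem}[Limit law of the torsion]\label{thm:H1}
Let $P$ be a finite set of primes containing $2$, and let $B$ be a finite abelian group whose order has all its prime factors in $P$. With $d=\dim_{\mathbb F_2}B/2B$,
\[
\lim_{n\to\infty}\pr\big(H_1(T_n)_P\cong B\big)
=\bigg(e^{-\lambda}\sum_{k=0}^d\frac{\lambda^k}{k!}\prod_{i=0}^{k-1}(2^d-2^i)\bigg)\frac{1}{|\Aut B|}\prod_{p\in P}\prod_{i\ge1}(1-p^{-i}).
\]
These limits sum to one. In particular, $H_1(T_n)_2$ is tight, and the Sylow subgroups at distinct primes are asymptotically independent.
\end{theorem}

\begin{remark}
The probability that $|H_1(T_n)|$ is odd tends to $e^{-\lambda}\prod_{i\ge1}(1-2^{-i})$. This is only about $0.05\%$ below the prediction \eqref{CL}, a difference that would be hard to see in simulations.
\end{remark}

\begin{remark}
Theorem \ref{thm:H1} contains \eqref{CL} for odd $p$. That case is due to \cite{Pre26}, which we do not use. Our proof depends on the determinantal structure of \eqref{def:T}, and does not address the conjecture of \cite{KLNP20} for the uniform measure on hypertrees.
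\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:ideas} recalls the moment method and explains the approach. Section \ref{sec:method} constructs the covering and states our main estimates. After some preliminaries in Section \ref{sec:prelim}, these estimates are proved in Sections \ref{sec:reg} and \ref{sec:patterns}. Section \ref{sec:pieces} identifies the M\"obius strips and the constant $\lambda$. Theorems \ref{thm:main} and \ref{thm:H1} are proved in Section \ref{sec:final}.

\subsection{Notation and conventions}

\subsubsection*{Asymptotic notation}
Throughout, $n$ is sufficiently large and $G$ is a fixed finite group of order $q$. Implied constants may depend on $G$ and on other parameters declared to be fixed. We use the scales
\begin{equation}\label{scales}
\varepsilon=n^{-1/3},\quad \gamma=n^{-1/15},\quad \delta=n^{-1/16},\quad \eta=n^{-1/100},\quad \kappa=1/\log n .
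\end{equation}

\subsubsection*{Matrices}
We write $\|\cdot\|_\op$, $\|\cdot\|_\HS$ and $\|\cdot\|_{S_\alpha}$ for the operator, Hilbert--Schmidt and Schatten norms, and $J$ for an all-ones matrix. Fix orientations of all edges and triangles on $[n]$. Let $\partial$ be the boundary matrix, with rows indexed by edges and columns by triangles. Its submatrix with rows $\Gamma$ and columns $S$ is $\partial[\Gamma,S]$, and $\partial_S$ is the submatrix with all rows and columns $S$.

\subsubsection*{Graphs and complexes}
We identify a graph $\Gamma$ with its set of edges, and $T=T_n$ with its set of triangles. The set of non-isolated vertices of $\Gamma$ is $V(\Gamma)$. A triangle \emph{meets} $\Gamma$ if it has an edge in $\Gamma$. We obtain $T_\Gamma$ from $T$ by deleting the edges of $\Gamma$ and the triangles that meet $\Gamma$.

When $V(\Gamma)\ne[n]$, our base point $o$ is the least vertex outside $V(\Gamma)$. The group $\pi_1(T_\Gamma)$ then has generators $\ell_{xy}=\ell_{yx}^{-1}$ for $xy\notin\Gamma$, with relations $\ell_{ox}=1$ for all $x$, and $\ell_{xy}\ell_{yz}\ell_{zx}=1$ for $xyz\in T_\Gamma$.

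\section{Relation to previous works and new ideas}\label{sec:ideas}

Since the work of Wood \cite{Woo17}, limit laws for random groups have usually been derived from their \emph{moments}, the expected numbers of surjections onto fixed finite groups. We use the following non-abelian moment theorem; see also \cite{SW22}.

\begin{theorem}[Sawin \cite{Saw20}]\label{thm:moments}
Let $Y,Y_1,Y_2,\dots$ be random finite groups of level $\cC$. Suppose that for some $C<\infty$ and all $G$ of level $\cC$,
\[
\lim_{n\to\infty}\E|\Sur(Y_n,G)|=\E|\Sur(Y,G)|\le C|G|^C .
\]
Then $\pr(Y_n\cong F)\to\pr(Y\cong F)$ for every $F$.
\end{theorem}

The moments of the Liu--Wood group are
\begin{equation}\label{LW}
\E|\Sur(\Pi_0,G)|=1 .
\end{equation}
Indeed, with $d$ generators and $d$ relations the moment is the probability that $d$ uniform elements generate $G$, which tends to one. The second moment is at most the number of subgroups of $G\times G$, so one may pass to the limit.

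To compute moments we count cochains. A \emph{cochain} is a map $f:[n]^2\to G$ with $f(x,x)=1$ and $f(y,x)=f(x,y)^{-1}$. It is \emph{flat} on a triangle $xyz$ if $f(x,y)f(y,z)f(z,x)=1$. If $f$ is flat on every triangle of $T_\Gamma$, it defines a homomorphism
\[
\varphi_f:\pi_1(T_\Gamma)\to G,\qquad \varphi_f(\ell_{xy})=f(o,x)f(x,y)f(y,o).
\]
Each homomorphism arises from exactly $q^{n-1+|\Gamma|}$ cochains. For $\sigma:[n]\to G$, the cochain $\sigma(x)^{-1}f(x,y)\sigma(y)$ is called \emph{equivalent} to $f$. It is flat on the same triangles and gives a conjugate homomorphism.

For abelian $G$, M\'esz\'aros \cite{Mes25a,Mes25c} bounded the probability that $f$ is flat on $T$ by a product over edges. He then summed over $f$ using a graphon large deviation principle modeled on \cite{CV11}, together with Gibbs' inequality. This determines the moments up to a factor $\exp(o(n^2))$. We begin with a product bound of the same kind, but we need precision $1+o(1)$.

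Our main tool is the method introduced by Cook and Dembo \cite{CD20} for upper tails of subgraph counts. They cover the space of adjacency matrices by few convex sets, built from low-rank approximations, on which the function of interest is nearly constant. Each convex set then obeys a large deviation bound with no error term. We apply this to the adjacency matrix of the covering graph of a cochain,
\begin{equation}\label{def:A}
A_f\big((x,g),(y,g')\big):=\1\big(g'=gf(x,y)\big),\qquad (x,g),(y,g')\in[n]\times G .
\end{equation}
This matrix is symmetric, has row sums $n$, and satisfies $\|A_f\|_\HS^2=qn^2$. Passing to an equivalent cochain permutes its rows and columns by $(x,g)\mapsto(x,g\sigma(x))$. The following form of the bound for convex sets is enough for us.

\begin{lemma}\label{lem:convex}
Let $f$ be a random cochain whose values $f(x,y)$, $x<y$, are independent. If a closed convex set $\cK$ of symmetric matrices is at Hilbert--Schmidt distance at least $t$ from $\E A_f$, then $\pr(A_f\in\cK)\le e^{-t^2/(4q)}$.
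\end{lemma}

\begin{proof}
There is a symmetric $U$ with $\|U\|_\HS=1$ and $\langle U,A-\E A_f\rangle\ge t$ for all $A\in\cK$. The value $f(x,y)$ contributes to $\langle U,A_f\rangle$ a term of modulus at most $2\sqrt q\,\|U_{xy}\|_\HS$, where $U_{xy}$ is the corresponding $q\times q$ block. Now apply Hoeffding's inequality.
\end{proof}

We use the covering twice. The first use shows that a flat cochain is almost always either quasirandom, or close to one with values in a proper subgroup. The second evaluates the contribution of the quasirandom cochains. If the centered matrix has $S_3$-norm at most $\eta n$, the relevant determinant can be truncated at degree of order $\eta^3n^2$. The covering shows that a larger norm has probability $\exp(-c\eta^2n^2)$. Because $\eta^3\log n=o(\eta^2)$, we can then average the truncated polynomial over \emph{all} cochains, and nearly every term vanishes.

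A cochain close to a proper subgroup leaves that subgroup on a sparse graph. A branching argument shows that this graph has bounded size, and this is where the M\"obius strips appear. We apply Theorem \ref{thm:moments} to the complex with the strips removed, and put them back at the end.

\section{Spectral regularity method for cochains}\label{sec:method}

\subsection{The covering, and a first application}

\begin{lemma}[cf.\ {\cite[Section 3]{CD20}}]\label{lem:cover}
The cochains can be partitioned into $\exp(O(n^{5/3}\log n))$ cells such that $\|A_f-A_{f'}\|_\op\le\varepsilon n$ whenever $f,f'$ lie in the same cell.
\end{lemma}

\begin{proof}
At most $16q/\varepsilon^2$ eigenvalues of $A_f$ exceed $\varepsilon n/4$ in modulus. Record these eigenvalues, and the coordinates of corresponding orthonormal eigenvectors, to precision $n^{-3}$. There are $\exp(O(\varepsilon^{-2}n\log n))$ records. Two matrices with the same record differ by at most $\varepsilon n/2+o(1)$ in operator norm.
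\end{proof}

Set $\widehat A_f:=A_f-J/q$, and call $f$ \emph{quasirandom} if $\|\widehat A_f\|_{S_3}\le\eta n$. We write $\pr_f$ and $\E_f$ for averages over a uniform cochain.

\begin{lemma}\label{lem:S3}
For some $c=c(G)>0$, we have $\pr_f(f\text{ is not quasirandom})\le\exp(-c\eta^2n^2)$.
\end{lemma}

\begin{proof}
Take a cell containing a cochain that is not quasirandom, and let $\cK$ be the convex hull of its matrices $A_f$. Since $\|U\|_{S_3}^3\le\|U\|_\op\|U\|_\HS^2$, the $S_3$-diameter of $\cK$ is $O(\varepsilon^{1/3}n)=o(\eta n)$. Also $\|\E_fA_f-J/q\|_\HS=O(\sqrt n)$. So $\cK$ is at distance at least $\eta n/2$ from $\E_fA_f$ in the $S_3$-norm, hence also in the Hilbert--Schmidt norm. Apply Lemma \ref{lem:convex} and sum over the $\exp(o(\eta^2n^2))$ cells.
\end{proof}

\subsection{Regularity and counting lemmas for cochains}

Call $f$ \emph{regular} if
\[
\|A_f^2-nA_f\|_\op\le\gamma n^2 .
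\]

\begin{prop}[Regularity lemma]\label{prop:reg}
Fix $s\ge0$.
\begin{enumerate}
\item[(a)] If $|\Gamma|\le s$, the expected number of irregular cochains that are flat on $T_\Gamma$ is at most $e^{-n}$.
\item[(b)] Let $f$ be regular but not quasirandom. Then there are a proper subgroup $H<G$ and a cochain $f'$ equivalent to $f$ such that the graph $\{xy:f'(x,y)\notin H\}$ has $O(\gamma n^2)$ edges and maximum degree at most $(1-\frac1{2q})n$.
\end{enumerate}
\end{prop}

We need to count quasirandom cochains while imposing side conditions on $T$. Call a random variable $\Phi$ \emph{tame} if, for a fixed constant $C$,
\[
\Phi=\sum_Da_D\1(T\cap D=\emptyset),\qquad \sum_D|a_D|\le\exp(C\delta n^2\log n),
\]
where $D$ ranges over sets of at most $C\delta n^3$ triangles. A product of boundedly many tame variables is tame. So is any bounded function of the presence of boundedly many given triangles.

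For a triangle $\tau$, put $\xi_\tau(f):=q\1(f\text{ is flat on }\tau)-1$. An edge is \emph{free} in a set of triangles if it lies in exactly one of them. Let $M:=\lceil6\eta^3n^2\rceil$.

\begin{prop}[Counting lemma]\label{prop:count}
Fix $s\ge0$. Let $|\Gamma|\le s$ and $V=V(\Gamma)\cup\{o\}$. Let $\psi(f)\in[0,1]$ depend only on the values of $f$ on edges inside $V$. Set
\[
X:=\E_f\Big[\psi(f)\1(f\text{ is quasirandom})\prod_{\tau\in T_\Gamma}(1+\xi_\tau(f))\Big],\qquad
Z_\Gamma:=\sum_{S'}q^{|S'|},
\]
where $S'$ ranges over nonempty subsets of $T_\Gamma$ with at most $M$ triangles and with all free edges inside $V$. Then for every tame $\Phi$,
\[
\big|\E[\Phi\cdot(X-\E_f\psi)]\big|\le\E\big[|\Phi|Z_\Gamma\big]+e^{-n}.
\]
\end{prop}

\subsection{Sparse defects}

Borrowing a term from coding theory, we call $\Gamma$ a \emph{stopping set} if no triangle of $T$ has exactly one edge in $\Gamma$. Unions and connected components of stopping sets are stopping sets. If $f'$ is flat on $T$, then the graph in Proposition \ref{prop:reg}(b) is a stopping set. At its vertices of large degree we must also remember the cosets $f'(x,y)H$. The next definition does this without reference to a group.

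A \emph{pattern} consists of the following data.
\begin{itemize}
\item A graph $\Gamma$, the \emph{support}, with at most $\delta n^2$ edges and maximum degree at most $(1-\kappa)n$. Its vertices of degree at least $\kappa n$ are called \emph{hubs}.
\item For each hub $x$, a partition of its neighbors into at most $\log n$ parts. We write $y\sim_xz$ if $y,z$ lie in the same part, or if neither is a neighbor of $x$.
\item A list of at most $\log n$ \emph{exceptional} triangles, which is empty if there are no hubs.
\end{itemize}
A pattern without hubs is thus just a graph. A triangle is \emph{permitted} if it satisfies the following two conditions.
\begin{enumerate}
\item[(P1)] It does not have exactly one edge in $\Gamma$.
\item[(P2)] If it is not exceptional and is written $xyz$ with $x$ a hub, then $y\sim_xz$ holds exactly when $yz\notin\Gamma$.
\end{enumerate}
We say that $T$ \emph{respects} the pattern if all its triangles are permitted. Let $N\ge1$ be the number of respected patterns, and $N_L$ the number of these whose support has more than $L$ edges. There are $\exp(O(\delta n^2\log n))$ patterns, and each permits every triangle that does not meet its support. Hence $N$ and $N_L$ are tame.

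\begin{prop}[Sparse defects have bounded size]\label{prop:patterns}
For each fixed $r\ge1$ we have $\E N^r=O(1)$. Moreover, $\limsup_n\E N_L\le Ce^{-L/50}$ for an absolute constant $C$ and every $L$.
\end{prop}

\section{Preliminary estimates for the determinantal measure}\label{sec:prelim}

Let $\sd$ be the signed edge--vertex incidence matrix of the complete graph. Then $\partial^\tran\sd=0$, $\partial\partial^\tran+\sd\sd^\tran=nI$ and $\sd^\tran\sd=nI-J$. By \cite{Lyo09}, $\pr(S\subseteq T)=\det(\partial_S^\tran\partial_S/n)$ for every set $S$ of triangles. Hadamard's inequality gives
\begin{equation}\label{inclusion}
\pr(S\subseteq T)\le(3/n)^{|S|}.
\end{equation}
Expanding in principal minors gives, for complex weights $w_\tau$,
\begin{equation}\label{genfun}
\E\prod_{\tau\in T}(1+w_\tau)=\det\big(I+n^{-1}\partial\diag(w)\partial^\tran\big).
\end{equation}
We also use the following identity, valid for square matrices $L$ and $C_2$:
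\begin{equation}\label{block}
\det\left(\begin{pmatrix}L&0\\0&0\end{pmatrix}+\begin{pmatrix}C_1\\C_2\end{pmatrix}\begin{pmatrix}C_1\\C_2\end{pmatrix}^{\!\tran}\right)=\det L\cdot(\det C_2)^2 .
\end{equation}
It holds because the matrix on the left is $O\diag(L,I)O^\tran$ with $O=\left(\begin{smallmatrix}I&C_1\\0&C_2\end{smallmatrix}\right)$.

For a set $Y$ of triangles, let $t_Y(e)$ be the number of them containing the edge $e$. The case $\Gamma=\emptyset$ of the next bound is a variant of \cite[Lemma 3.2]{Mes25a}.

\begin{lemma}\label{lem:det}
If $\Gamma$ has maximum degree at most $n/4$, then
\begin{equation}\label{Fischer}
\pr(T\subseteq Y)\le \frac{e^{8|\Gamma|/n}}{n^{|\Gamma|}}\sum_{S\subseteq Y,\,|S|=|\Gamma|}(\det\partial[\Gamma,S])^2\ \prod_{e\notin\Gamma}\frac{t_Y(e)+2}n .
\end{equation}
If $|\Gamma|=|S|=s$ is fixed and every triangle of $S$ meets $\Gamma$, then
\begin{equation}\label{occur}
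\pr(\text{the triangles of $T$ meeting $\Gamma$ are exactly those of $S$})=(e^{-2s}+o(1))\frac{(\det\partial[\Gamma,S])^2}{n^s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sd_\Gamma$ be $\sd$ with the rows in $\Gamma$ set to zero, and put $\Sigma_\Gamma=(\partial_Y\partial_Y^\tran+\sd_\Gamma\sd_\Gamma^\tran)/n$. By \eqref{genfun}, $\pr(T\subseteq Y)=\det\Sigma_\emptyset$.

Let the columns of $U$ be an orthonormal basis of the vectors in $\mathbb R^n$ with sum zero. The edge space is the orthogonal sum of the images of $\partial$ and $\sd$, and the columns of $\sd U/\sqrt n$ are an orthonormal basis of the latter. Apply \eqref{block} in this decomposition, with $C_1,C_2$ the two blocks of $\sd_\Gamma U/\sqrt n$. Then $C_2=U^\tran(I-\Delta/n)U$, where $\Delta$ is the Laplacian of $\Gamma$. Therefore
\begin{equation}\label{gauge}
\det\Sigma_\Gamma=\pr(T\subseteq Y)\det(I-\Delta/n)^2 .
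\end{equation}
The eigenvalues of $\Delta/n$ lie in $[0,\frac12]$ and sum to $2|\Gamma|/n$, so the last factor lies between $e^{-8|\Gamma|/n}$ and $1$. By Fischer's inequality, $\det\Sigma_\Gamma$ is at most its principal minor on $\Gamma$ times its other diagonal entries. Expanding that minor by Cauchy--Binet gives \eqref{Fischer}.

For \eqref{occur}, note that the rows of $\partial_T$ indexed by the edges avoiding $o$ form a square presentation matrix of the finite group $H_1(T)$. Hence
\begin{equation}\label{indep}
\text{the rows of $\partial[\Gamma,T]$ are linearly independent whenever $V(\Gamma)\neq[n]$.}
\end{equation}
In particular, at least $s$ triangles of $T$ meet $\Gamma$. So the event in \eqref{occur} is $\{T\subseteq Y\}$, where $Y$ consists of $S$ and all triangles that do not meet $\Gamma$. Applying \eqref{block} to the splitting of the edges into $\Gamma^c$ and $\Gamma$ gives
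\[
\det\Sigma_\Gamma=n^{-s}(\det\partial[\Gamma,S])^2\det(I-K/n).
\]
Here $K=\partial[\Gamma^c,Y']\partial[\Gamma^c,Y']^\tran$, with $Y'$ the set of all triangles meeting $\Gamma$. We have $\|K\|_\op\le3s$ and $\Tr K=2sn+O(1)$, so $\det(I-K/n)\to e^{-2s}$. Now use \eqref{gauge}.
\end{proof}

The next lemma controls $Z_\Gamma$. The division into heavy and light vertices follows the count of minimal cores in \cite{ALLM13}.

\begin{lemma}\label{lem:cores}
Fix $Q\ge1$, and let $V\subseteq[n]$ be nonempty and of bounded size. Then $\sum_S(Q/n)^{|S|}=o(1)$, where $S$ ranges over nonempty sets of at most $n^{1.98}$ triangles that contain no boundary of a tetrahedron and have all their free edges inside $V$.
\end{lemma}

\begin{proof}
Call two triangles adjacent if they share an edge. Each component of such an $S$ satisfies the same conditions. If $\omega$ is the sum over connected $S$, the full sum is thus at most $e^\omega-1$. So let $S$ be connected, with $j$ triangles.

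A vertex of $S$ outside $V$ lies in at least three triangles, since its link has minimum degree at least two. Hence there are at most $j$ such vertices. Equality would force the link of every vertex to be a $3$-cycle, so that $S$ is the boundary of a tetrahedron. Each fixed $j$ therefore contributes $O(1/n)$.

Now let $j\ge b:=|V|^2$, so that $S$ has at most $2j$ edges. Put $d=2\sqrt j$. Call a vertex \emph{heavy} if it lies on more than $d$ edges of $S$, and \emph{light} otherwise. There are at most $d$ heavy vertices.

We encode $S$ by its heavy vertices, a first triangle, and a sequence of at most $3j$ steps. An edge is \emph{known} once a triangle containing it has been listed. Each step takes the first known edge that is not yet closed, giving priority to edges with a light endpoint. If all triangles through this edge have been listed, the step closes it. Otherwise the step lists one more, by naming its apex. Such a step is \emph{cheap} if the apex is heavy, or is joined by a known edge to a light endpoint of the current edge. A cheap step has at most $3d$ choices.

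Let $u$ count the cheap steps, and let $j_i$ count the other listing steps whose current edge has $i$ heavy endpoints. All but $b$ edges are used again after they first appear. At least $2j_0+j_1$ edges have two light endpoints, and such edges are reused at most $j_0+3u$ times in total. By the priority rule, a step counted by $j_2$ creates two new edges with exactly one heavy endpoint. Such edges are reused at most $2j_1+2u$ times. Thus
\[
j_0+j_1\le3u+b,\qquad 2j_2\le2j_1+2u+b .
\]
Since $j-1=u+j_0+j_1+j_2$, we get $u\ge j/8-b$. As $3d/n\le6n^{-1/100}$, the contribution of size $j$ is at most
\[
(Q/n)^j\,(n+1)^d\,n^3\,3^{3j}\,n^{j-1}\,(6n^{-1/100})^{j/8-b}.
\]
This is at most $n^{-j/1000}$ once $j$ exceeds a constant depending on $b$.
\end{proof}

\section{Proof of the regularity and counting lemmas}\label{sec:reg}

\subsection{Proof of Proposition \ref{prop:reg}(a)}
For an edge $e=xy$ with $x<y$, define a probability measure on $G$ by
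\[
W^f_e(g):=\tfrac1n\big|\{z\in[n]:f(x,z)f(z,y)=g\}\big|=\tfrac1nA_f^2\big((x,1),(y,g)\big).
\]
Let $Y$ consist of the triangles that meet $\Gamma$ or on which $f$ is flat. For $e\notin\Gamma$ we have $t_Y(e)+2\le nW_e^f(f(e))+s$, because $z=x$ and $z=y$ are counted in $W_e^f(f(e))$. Put $\theta=\sqrt\varepsilon$. Applying \eqref{Fischer} with the empty graph gives
\begin{equation}\label{product}
\pr(f\text{ is flat on }T_\Gamma)\le\theta^{-s}\prod_e\big(W_e^f(f(e))+\theta\big).
\end{equation}

Fix a cell of Lemma \ref{lem:cover} containing an irregular cochain $f_0$. Let $\nu$ be the product measure on cochains with marginals $(W_e^{f_0}+\theta)/(1+q\theta)$. For $f$ in the cell,
\[
\|A_f^2-A_{f_0}^2\|_\HS\le\|A_f-A_{f_0}\|_\op\big(\|A_f\|_\HS+\|A_{f_0}\|_\HS\big)=O(\varepsilon n^2).
\]
By Cauchy--Schwarz, $\sum_{e,g}|W_e^f(g)-W_e^{f_0}(g)|=O(\varepsilon n^2)$. The right side of \eqref{product} is therefore at most
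\[
\theta^{-s}\,e^{O(\varepsilon n^2/\theta)}\,(1+q\theta)^{\binom n2}\,\nu(f)=e^{O(\theta n^2)}\nu(f).
\]

Under $\nu$, each entry of the mean of $A_f$ is within $O(\theta)$ of the corresponding entry of $A_{f_0}^2/n$. Since $f_0$ is irregular, this mean is at operator-norm distance at least $(\gamma-\varepsilon-O(\theta))n\ge\gamma n/2$ from the convex hull of the matrices in the cell. By Lemma \ref{lem:convex}, the cell has $\nu$-measure at most $\exp(-\gamma^2n^2/(16q))$. Summing over cells bounds the expectation by
\[
\exp\big(O(n^{5/3}\log n)+O(n^{11/6})-n^{28/15}/(16q)\big)\le e^{-n}.
\]
\qed

\subsection{Proof of Proposition \ref{prop:reg}(b)}
The statement is an approximate analogue of the theorem of Kawada and It\^o \cite{KI40} that an idempotent probability measure is uniform on a subgroup.

The symmetric stochastic matrix $P=A_f/n$ has eigenvalues $1=\mu_1\ge\mu_2\ge\cdots$, with $\sum_i\mu_i^2=q$ and $|\mu_i(1-\mu_i)|\le\gamma$. So each $\mu_i$ is within $2\gamma$ of $0$ or $1$. For $u\in[n]\times G$ let $b_u=P^2(u,\cdot)$, a probability vector with entries at most $1/n$. Let $d(u,v)$ be the total variation distance between $b_u$ and $b_v$. For $j=1,2$,
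\begin{equation}\label{energy}
\sum_{u,v}P^j(u,v)d(u,v)^2\le\frac{qn}4\sum_{u,v}P^j(u,v)\|b_u-b_v\|_2^2=\frac{qn}2\sum_i\mu_i^4(1-\mu_i^j)=O(\gamma n).
\end{equation}
Put $\rho_u=\sum_vb_u(v)d(u,v)$, so that $\sum_u\rho_u^2=O(\gamma n)$. Multiply the inequality $d(u,u')\le d(u,v)+d(u',v)$ by $\min(b_u(v),b_{u'}(v))$ and sum over $v$. This gives
\begin{equation}\label{dichotomy}
d(u,u')\big(1-d(u,u')\big)\le\rho_u+\rho_{u'} .
\end{equation}

Call $u$ \emph{good} if $\rho_u\le1/20$. All but $O(\gamma n)$ vertices are good. By \eqref{dichotomy}, two good vertices are at distance at most $1/5$ or at least $4/5$. Hence $d\le1/5$ is an equivalence relation on good vertices. Call an edge of the covering graph \emph{broken} unless it joins two good vertices in the same class. By \eqref{energy} with $j=1$, there are $O(\gamma n^2)$ broken edges.

Left multiplication by $G$ preserves the covering graph and permutes the classes. So some good vertex $(x_0,1)$ lies on only $O(\gamma n)$ broken edges. Let $\mathcal U$ be its class, and let $H$ be the stabilizer of $\mathcal U$. Passing to an equivalent cochain, we may assume that $f(x_0,y)=1$ for all $y$. Then the set $Y=\{y:(y,1)\in\mathcal U\}$ omits only $O(\gamma n)$ vertices. For $y\in Y$, we have $(y,g)\in\mathcal U$ exactly when $g\in H$. If $y,z\in Y$ and $f(y,z)\notin H$, the edge from $(y,1)$ to $(z,f(y,z))$ is thus broken. It follows that $f$ leaves $H$ on $O(\gamma n^2)$ edges.

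Suppose that $H=G$. Then $\mathcal U$ omits only $O(\gamma n)$ vertices, so by \eqref{dichotomy} the average of $d(u,u')$ over all pairs is $O(\sqrt\gamma)$. The average $\bar b$ of the vectors $b_u$ is uniform, and therefore
\[
\sum_{i\ge2}\mu_i^4=\sum_u\|b_u-\bar b\|_2^2\le\frac1n\sum_u\|b_u-\bar b\|_1=O(\sqrt\gamma).
\]
This forces $|\mu_i|\le2\gamma$ for all $i\ge2$. Then $\|\widehat A_f\|_{S_3}^3\le2\gamma qn^3\le\eta^3n^3$, contrary to the assumption. So $H$ is proper.

Finally, suppose that a vertex $x$ lies on more than $(1-\frac1{2q})n$ edges where $f\notin H$. Some coset $gH$ contains $f(x,y)$ for at least $(n-1)/q$ vertices $y\ne x$. The equivalence with $\sigma(x)=g$, and $\sigma=1$ elsewhere, strictly decreases the number of edges where $f\notin H$. Repeating this until no such vertex remains gives $f'$.
\qed

\subsection{Proof of Proposition \ref{prop:count}}
Define the truncation
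\[
\widetilde X:=\E_f\Big[\psi(f)\sum_{S'\subseteq T_\Gamma,\ |S'|\le M}\ \prod_{\tau\in S'}\xi_\tau(f)\Big].
\]
If $S'$ has a free edge that is not inside $V$, averaging over the value of $f$ on that edge kills the corresponding term. Hence $|\widetilde X-\E_f\psi|\le Z_\Gamma$. Since $\delta\log n=o(\eta^3)$, it suffices to prove that
\begin{equation}\label{count.goal}
\big|\E[\1(T\cap D=\emptyset)(X-\widetilde X)]\big|\le\exp(-\eta^3n^2)\qquad\text{whenever }|D|=O(\delta n^3).
\end{equation}

For a fixed $f$, consider the polynomial
\[
F_f(t)=\sum_ja_j(f)t^j:=\E\Big[\1(T\cap D=\emptyset)\prod_{\tau\in T_\Gamma}(1+t\xi_\tau(f))\Big].
\]
By \eqref{genfun}, $F_f(t)=\det(I+K)$ with $K=\partial\diag(w)\partial^\tran/n$. Here $w_\tau=-1$ on $D$, $w_\tau=0$ on the other triangles meeting $\Gamma$, and $w_\tau=t\xi_\tau(f)$ elsewhere. Hadamard's inequality gives
\begin{equation}\label{Had}
|F_f(t)|\le\exp\big(\operatorname{Re}\Tr K+\tfrac12\|K\|_\HS^2\big).
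\end{equation}

Let $|t|=2$ and let $f$ be quasirandom. Each row of $K$ has at most $2n$ nonzero off-diagonal entries, all of size $O(1/n)$. They contribute $O(n)$ to $\|K\|_\HS^2$. Since $\widehat A_f^2=A_f^2-nJ/q$, the diagonal entry at $e=xy$ is
\[
K_{ee}=tk_e+r_e,\qquad k_e:=\frac qn\widehat A_f^2\big((x,1),(y,f(x,y))\big),\qquad r_e=O\Big(\frac{1+b_e}n\Big).
\]
Here $b_e\le n$ counts the triangles through $e$ that lie in $D$ or meet $\Gamma$. Thus $\sum_e(|r_e|+|r_e|^2)=O(\delta n^2)$. Using $\widehat A_fJ=0$, we also have
\[
\sum_ek_e=\frac{\Tr(\widehat A_f^2A_f)}{2n}+O(n)=\frac{\Tr\widehat A_f^3}{2n}+O(n),\qquad
\sum_ek_e^2\le\frac{q^2}{n^2}\|\widehat A_f\|_{S_4}^4\le q^2\eta^4n^2 .
\]
By \eqref{Had}, $|F_f(t)|\le\exp(2\eta^3n^2)$ on the circle $|t|=2$. Cauchy's estimate now gives
\begin{equation}\label{tail}
\sum_{j>M}|a_j(f)|\le2^{-M}\exp(2\eta^3n^2)\le\exp(-2\eta^3n^2)\qquad\text{for quasirandom }f .
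\end{equation}

For every $f$ we have the crude bound
\begin{equation}\label{head}
\sum_{j\le M}|a_j(f)|\le\sum_{j\le M}\binom mjq^j=\exp\big(O(\eta^3n^2\log n)\big).
\end{equation}
The left side of \eqref{count.goal} is at most the bound \eqref{tail}, plus the bound \eqref{head} times the probability that $f$ is not quasirandom. As $\eta^3\log n=o(\eta^2)$, Lemma \ref{lem:S3} completes the proof.
\qed

\section{Proof of Proposition \ref{prop:patterns}: sparse defects}\label{sec:patterns}

Fix $r$. We bound the sum, over $r$-tuples of patterns, of the probability that $T$ respects all of them. Let $\Gamma_1,\dots,\Gamma_r$ be the supports, and let $Y$ be the set of triangles permitted by all $r$ patterns.

\subsection{Separating the hubs}
Give each edge the \emph{color} $c(e)=(\1(e\in\Gamma_i))_{i\le r}\in\{0,1\}^r$. By (P1), if a triangle of $Y$ has an edge of color $0$, then its other two edges have equal colors.

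Let $\mathcal H$ be the set of vertices that are hubs of at least one pattern, and put $h=|\mathcal H|\le2r\delta n/\kappa$. Call the other vertices \emph{low}. Let $\Gamma_0$ be the colored graph of edges of nonzero color between low vertices. It has maximum degree at most $r\kappa n$. Write $s_0=|\Gamma_0|$, and let $d_y$ be the degree of $y$ in $\Gamma_0$.

For $x\in\mathcal H$ and $y\ne x$, define a \emph{label} $c_x(y)$. For each $i$ it records whether $xy\in\Gamma_i$ and, if $x$ is a hub of the $i$th pattern, which part contains $y$. There are at most $Q:=(1+\log n)^r$ labels. The \emph{hub data} are $\mathcal H$, the labels and the exceptional lists. Together with $\Gamma_0$ they determine the tuple. In terms of the hub data, set
\[
p_x(\alpha):=\frac1n\big|\{y\text{ low}:c_x(y)=\alpha\}\big|,\qquad
a:=\frac1n\sum_{x\in\mathcal H}\big|\{\{y,z\}\text{ low}:c_x(y)\ne c_x(z)\}\big| .
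\]
A hub of $\Gamma_i$ has at least $\kappa n/2$ low neighbors and at least $\kappa n/2$ low non-neighbors in $\Gamma_i$. One of these two numbers is at least $n/3$. Hence
\begin{equation}\label{a.lower}
a\ge\kappa hn/6 .
\end{equation}

Apply \eqref{Fischer} with the graph $\Gamma_0$. Edges inside $\mathcal H$ contribute factors at most one. There are two other kinds of edges outside $\Gamma_0$.

\emph{Edges $xy$ with $x\in\mathcal H$ and $y$ low.} If $xyz\in Y$ is not exceptional, $z$ is low and $yz\notin\Gamma_0$, then $c_x(z)=c_x(y)$. With $\theta:=\sqrt\delta$, this gives
\[
\frac{t_Y(xy)+2}n\le p_x(c_x(y))+\frac{h+r\log n+d_y}n\le\big(p_x(c_x(y))+\theta\big)e^{d_y/(\theta n)}.
\]
The exponential factors multiply to $\exp(2hs_0/(\theta n))=e^{o(s_0)}$.

\emph{Edges of color $0$ between low vertices.} The factor at such an edge $e$ is at most $e^{-b_e/n}$, where $b_e$ counts the triangles through $e$ that are not in $Y$. Each edge of $\Gamma_0$ lies in $(1-o(1))n$ triangles on low vertices whose other two edges have color $0$. Each of these adds $2$ to $\sum_eb_e$. Each triangle $xyz$ counted by $na$ adds $1$, unless it is exceptional or $yz\in\Gamma_0$. So
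\[
\frac1n\sum_eb_e\ge(2-o(1))s_0+a-o(1).
\]

Combining these estimates,
\begin{equation}\label{tuple}
\pr(T\subseteq Y)\le2e^{-a}\prod_{x\in\mathcal H,\ y\text{ low}}\big(p_x(c_x(y))+\theta\big)\cdot\Big(\frac{e^{-1.95}}n\Big)^{s_0}\sum_{S\subseteq Y,\,|S|=s_0}(\det\partial[\Gamma_0,S])^2 .
\end{equation}

\begin{claim}\label{claim}
Uniformly over the hub data,
\[
\sum_{\Gamma_0}\Big(\frac{e^{-1.93}}n\Big)^{s_0}\sum_{S\subseteq Y,\,|S|=s_0}(\det\partial[\Gamma_0,S])^2=O(e^{a/2}).
\]
\end{claim}

We first deduce the proposition. If $h=0$, there are no hub data and $a=0$. By \eqref{tuple} and the claim, the sum of $e^{s_0/50}\pr(T\subseteq Y)$ over such tuples is $O(1)$.

Let $h\ge1$. For each $x\in\mathcal H$, first choose $p_x$ and then sum over the labels of the low vertices. The product in \eqref{tuple}, summed over all hub data with $|\mathcal H|=h$, is thus at most
\[
n^{O(\log n)}\big(n\,Q^h(n+1)^Q(1+Q\theta)^n\big)^h=\exp(o(\kappa hn)).
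\]
By \eqref{a.lower} and the claim, the tuples with hubs contribute at most $\sum_{h\ge1}\exp(-\kappa hn/13)=o(1)$. This proves $\E N^r=O(1)$. The case $r=1$ gives the bound on $\E N_L$.
\qed

\subsection{Proof of Claim \ref{claim}}
An \emph{anchor} is a triangle $xyz$ with $x\in\mathcal H$ and $y,z$ low, together with a nonzero color for $yz$ that puts the triangle in $Y$. This notion depends only on the hub data.

Suppose the triangle is not exceptional. If $x$ is a hub of the $i$th pattern, then (P2) determines the $i$th coordinate of $c(yz)$ from the labels. If it is not, then (P1) does so, unless both $xy$ and $xz$ lie in $\Gamma_i$. The latter happens for at most $(\kappa n)^2$ pairs $yz$. A coordinate determined in either way can be nonzero only if $c_x(y)\ne c_x(z)$. By \eqref{a.lower}, the number of anchors is therefore at most
\begin{equation}\label{anchors}
na+O(h\kappa^2n^2)\le2na .
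\end{equation}

Take a pair $(\Gamma_0,S)$ with nonzero determinant. Split it into the connected components of the incidence relation between its edges and its triangles, and call these \emph{clusters}. A cluster $(\Gamma',S')$ has $\ell$ edges and $\ell$ triangles for some $\ell$, and its determinant is nonzero. Each of its triangles is an anchor, or has exactly two edges in $\Gamma'$ and these have the same color, or has three edges in $\Gamma'$. Give the cluster the weight
\[
\omega=(e^{-1.9}/n)^\ell(\det\partial[\Gamma',S'])^2 .
\]
The determinant factors over clusters. So the sum in the claim is at most $\exp(\sum e^{-0.03\ell}\omega)$, with the inner sum taken over all possible clusters. It suffices to show that
\begin{equation}\label{clusters}
\sum_{\text{clusters with an anchor}}\omega\le\frac a2,\qquad\quad
\sum_{\text{clusters with $\ell$ edges and no anchor}}\omega=O(\ell^2).
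\end{equation}

\emph{Exploration.} Start from an anchor and its edge if the cluster has an anchor, and otherwise from any colored edge. Process the known edges in order of discovery, breaking ties lexicographically. When processing $yz$, list all triangles of the cluster through $yz$ that have not yet appeared. Describe each by its apex and the colors of its other two edges, writing $0$ for an edge outside $\Gamma'$. Its \emph{children} are those of its edges in $\Gamma'$ that were not yet known.

Let $\mu=4^{-r}/1800$. At each step we declare at most $b$ apexes \emph{special}, as follows.
\begin{itemize}
\item In the second sum of \eqref{clusters}, if $\ell+1\le\mu^2n$, all known vertices are special, and $b=\ell+1$.
\item In all other cases, the special vertices are those of $\mathcal H$ and those joined to $y$ or $z$ by a known edge, and $b=\mu^2n$.
\end{itemize}
Each listed triangle is then of one of three kinds, to which we assign costs:
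\begin{center}
\begin{tabular}{l|c|c|c}
kind & children & options, at most & cost\\ \hline
\emph{plain}: apex not special, two edges in $\Gamma'$ & $1$ & $2n$ & $1/n$\\
\emph{forking}: apex not special, three edges in $\Gamma'$ & $2$ & $4^rn$ & $9\mu/n$\\
\emph{special}: apex special & $0,1$ or $2$ & $4^rb$ & $9\mu/b$
\end{tabular}
\end{center}
The cost of an exploration is the product of the costs of its listed triangles, times $e^{-1.9}$ for each processed edge.

When one edge is processed, summing over all possible lists gives
\[
e^{-1.9}\sum_{\text{lists}}\ \prod_{\text{triangles}}\big(\text{cost}\cdot4^{-\text{children}}\big)\le\exp\big(-1.9+\tfrac12+18\cdot4^r\mu\big)=e^{-1.39}<\tfrac14 .
\]
Weight each partial exploration by its cost times $4^{-u}$, where $u$ is the number of its unprocessed known edges. The last display shows that the total weight does not increase from one step to the next. Hence the completed explorations from a given start have total cost at most $1/4$.

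\emph{Comparing weight and cost.} Let $k_f$ and $k_s$ count the forking and special triangles. The column of a plain triangle has two nonzero entries, at its parent edge and at its child. Working in reverse order of discovery, add or subtract the child's row to clear the parent's entry, and expand along that column. This does not increase the $\ell^1$-norm of any remaining column. These norms are at most $3$, and at most $1$ for a starting anchor. Thus
\[
(\det\partial[\Gamma',S'])^2\le9^{k_f+k_s}.
\]
There are $\ell-1$ children in all, and at least $\ell-1$ listed triangles, so $k_f\le k_s$. It follows that
\[
\omega\le\frac{\text{cost}}n\quad\text{with an anchor},\qquad\quad
\omega\le\Big(\frac b{\mu^2n}\Big)^{k_s}\cdot\text{cost}\quad\text{without one}.
\]
The first bound of \eqref{clusters} now follows from \eqref{anchors}.

Without an anchor there are $O(n^2)$ starts, which gives the second bound when $\ell+1>\mu^2n$. For smaller $\ell$, note that $\Gamma'$ is not bipartite. Otherwise, orienting all its edges from one side to the other would give a vanishing combination of the rows of $\partial[\Gamma',S']$. So the connected graph $\Gamma'$ has at most $\ell$ vertices. It has exactly $2+\ell-k_s$ vertices, because the new vertices are the apexes that are not special. Hence $k_s\ge2$, and the sum is $O(n^2(b/n)^2)=O(\ell^2)$.
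\qed

\section{Stopping sets of bounded size}\label{sec:pieces}

This section extends the analysis of five-cycles in \cite{Mes24}. Cocycles of bounded support are also the subject of \cite{Mes26}, and we claim no novelty for the description of their supports. What we need is their effect on the fundamental group, and their joint law.

\subsection{Pieces}
A \emph{piece} is a pair $(\Gamma,S)$, where $\Gamma$ is a nonempty connected graph and $S$ is a set of triangles with at least two edges in $\Gamma$ each, such that
\[
|V(\Gamma)|=|\Gamma|=|S|,\qquad\det\partial[\Gamma,S]\ne0 .
\]
It is a \emph{M\"obius piece} if no triangle of $S$ has three edges in $\Gamma$. A \emph{configuration} is a vertex-disjoint union of pieces, possibly empty. It \emph{occurs} if $S$ is exactly the set of triangles of $T$ that meet $\Gamma$.

Each triangle of $S$ with exactly two edges in $\Gamma$ is called a \emph{link} between those edges. The links form a graph $\cJ$ with vertex set $\Gamma$.

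\begin{lemma}\label{lem:piece}
For a piece, $\cJ$ is connected. For a configuration with $k$ M\"obius pieces, there are words $w=(w_1,\dots,w_k)$ in the generators $\ell_{xy}$ with $x,y\in V(\Gamma)$ and $xy\notin\Gamma$, with the following properties. Each word is nonempty, no generator is used twice among them, and whenever the configuration occurs,
\[
\pi_1(T)\cong\pi_1(T_\Gamma)[\sqrt w\,].
\]
\end{lemma}

\begin{proof}
It is enough to treat one piece, say with $s$ edges. Let $C$ be the unique cycle of $\Gamma$. A link between $xy$ and $xz$ carries the orientation $x\to y$ to $x\to z$, and $y\to x$ to $z\to x$. Call a cycle of $\cJ$ \emph{twisted} if going around it reverses orientation. The square submatrix of $\partial$ along the cycle has determinant $\pm2$ if the cycle is twisted, and $0$ otherwise.

The columns in $S$ are independent, so every cycle of $\cJ$ is twisted. Its edges cannot form a bipartite subgraph of $\Gamma$. So it visits every edge of $C$, and $C$ is odd. Moreover, every component of $\cJ$ contains an edge of $C$. Otherwise, orienting its edges across a bipartition would give a vanishing combination of rows. Thus $\cJ$ is connected if it has a cycle. For a M\"obius piece there are $s$ links, so $\cJ$ is connected and has exactly one cycle. For any other piece, $C$ bounds a triangle of $S$ and there are $s-1$ links, so $\cJ$ is a tree.

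Consider a path in $\cJ$ between two edges of $C$ that visits no other edge of $C$. Its interior edges lie in the tree hanging from a single vertex $x$ of $C$. If the path entered the branch below an edge $xw$, it could not return without repeating $xw$. So all edges of the path contain $x$. We call such a path a \emph{fan} at $x$.

The group $\pi_1(T)$ is obtained from $\pi_1(T_\Gamma)$ by adding the generators in $\Gamma$ and the relations in $S$. A link gives a relation $\ell_{xz}=\ell_{xy}\ell_{yz}$ with $yz\notin\Gamma$. The links of a spanning tree of $\cJ$ therefore eliminate all the new generators but one.

In the M\"obius case, keep a generator $t$ on the cycle of $\cJ$. The last relation has the form $t^{-1}=utv$, where $u$ and $v$ together use the third edge of each link on that cycle once. These third edges are distinct, since $\Gamma$ has no $4$-cycle. The relation says $(tu)^2=v^{-1}u$, so we take $w=v^{-1}u$.

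In the other case, let $C=xyz$. No edge lies in fans at all three of $x,y,z$. So one edge of $C$, say $xy$, lies between the other two in the tree $\cJ$. The two fans give $\ell_{xz}=\ell_{xy}u$ and $\ell_{yz}=\ell_{yx}v$, for words $u,v$ in the old generators. The relation of the triangle $xyz$ becomes $v=\ell_{xy}u$. This eliminates the last generator, and the group is unchanged.
\end{proof}

For an isomorphism type $\fp$ of piece $(\Gamma,S)$, put
\[
\lambda_\fp:=e^{-2|\Gamma|}(\det\partial[\Gamma,S])^2/|\Aut\fp| .
\]
By \eqref{occur}, this is the limit of the expected number of copies of $\fp$ that occur.

\begin{lemma}\label{lem:lambda}
The sum of $\lambda_\fp$ over all M\"obius types is $\lambda$.
\end{lemma}

\begin{proof}
By the preceding proof, a M\"obius piece is built as follows. Choose an odd cycle $C$ of length $j\ge3$. At each of its vertices, join the two edges of $C$ by a fan through a sequence of new pendant edges. When $j=3$ these sequences must be nonempty. Then grow trees of links from the edges present, each link choosing an endpoint of its parent edge and a new vertex. Every such choice gives a M\"obius piece with determinant $\pm2$, because the cycle of $\cJ$ reverses direction along $C$ exactly $j$ times.

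We count with exponential generating functions, giving each edge weight $e^{-2}$. An edge together with its tree of links has weight equal to the least positive solution of $R=e^{-2}e^{2R}$. An edge of $C$ together with the next fan has weight $R/(1-R)$, or $R^2/(1-R)$ if the sequence must be nonempty. The cycle contributes a factor $1/(2j)$, and the squared determinant is $4$. Summing over $j$ gives \eqref{def:lambda}.
\end{proof}

\subsection{The Poisson limit}
For a configuration $(\Gamma,S)$, let $\cE_{\Gamma,S}$ be the event that it occurs and that every respected pattern has its support inside $\Gamma$. For configurations of bounded size these events are disjoint. For an isomorphism type $\ft$ of configuration, let $\cE_\ft$ be the union of $\cE_{\Gamma,S}$ over the copies of $\ft$ in $[n]$. These events do not depend on a group $G$.

Fix $L$. Let $N_L'$ be $N_L$ plus the number of stopping sets $\Gamma$ with at most $L$ edges that are met by more than $|V(\Gamma)|$ triangles of $T$. Put $\cG_L=\{N_L'=0\}$. A triangle of $T$ that meets a stopping set $\Gamma$ lies inside $V(\Gamma)$. Hence $N_L'$ is tame, and \eqref{inclusion} gives $\E N_L'=\E N_L+O(1/n)$. By Proposition \ref{prop:patterns},
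\begin{equation}\label{good}
\lim_{L\to\infty}\limsup_{n\to\infty}\pr(\cG_L^c)=0 .
\end{equation}

\begin{lemma}\label{lem:good}
On $\cG_L$, there is an occurring configuration $(\Gamma_\star,S_\star)$ with $|\Gamma_\star|\le L$ such that the respected patterns are exactly the unions of components of $\Gamma_\star$.
\end{lemma}

\begin{proof}
On $\cG_L$, the respected patterns are the stopping sets with at most $L$ edges. The union of two of them has at most $2L$ edges, so it is again a respected pattern. Hence there is a largest one, $\Gamma_\star$.

Let $\Gamma$ be a component of $\Gamma_\star$, met by $t$ triangles of $T$. By \eqref{indep}, $t\ge|\Gamma|$ and $\Gamma$ is not bipartite. So $|V(\Gamma)|\le|\Gamma|\le t\le|V(\Gamma)|$, and $\Gamma$ with these triangles is a piece. A stopping set inside $\Gamma_\star$ that contains one end of a link contains the other. By Lemma \ref{lem:piece}, it is a union of components.
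\end{proof}

\begin{prop}\label{prop:Poisson}
For each type $\ft$, the probability $\pr(\cE_\ft)$ has a positive limit $p_\ft$. The sum of $p_\ft$ over the types with exactly $k$ M\"obius pieces is $e^{-\lambda}\lambda^k/k!$.
\end{prop}

\begin{proof}
Let $K_\fp$ count the occurring copies of the piece $\fp$. A joint factorial moment of these variables, of orders $r_\fp$ with sum $r$, counts $r$-tuples of distinct occurring pieces. By \eqref{occur}, the vertex-disjoint tuples contribute $\prod_\fp\lambda_\fp^{r_\fp}+o(1)$. By Lemma \ref{lem:good}, the others contribute at most $\E[N^r\1(\cG_L^c)]$ for every $L$. This is negligible by Proposition \ref{prop:patterns} and \eqref{good}.

So the $K_\fp$ converge jointly to independent Poisson variables with means $\lambda_\fp$. Also $\sum_\fp\lambda_\fp\le\liminf_n\E N<\infty$. Suppose $\ft$ has $k_\fp$ pieces of type $\fp$, and let $L$ be large. On $\cG_L$, the event $\cE_\ft$ holds exactly when $K_\fp=k_\fp$ for all types with at most $L$ edges. By \eqref{good}, $p_\ft=\prod_\fp e^{-\lambda_\fp}\lambda_\fp^{k_\fp}/k_\fp!$. Now apply Lemma \ref{lem:lambda}.
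\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:H1}: the limit laws}\label{sec:final}

Fix a type $\ft$ with $s$ edges and $k$ M\"obius pieces. On $\cE_\ft$, let $(\Gamma,S)$ be the copy for which $\cE_{\Gamma,S}$ holds. Put $\pi'=\pi_1(T_\Gamma)$, and let $w\in(\pi')^k$ be given by Lemma \ref{lem:piece}.

\subsection{Moments of the marked group}

\begin{prop}\label{prop:marked}
For every finite group $G$ and every $g\in G^k$,
\[
\E\Big[\big|\{\varphi\in\Sur(\pi',G):\varphi(w)=g\}\big|\ \Big|\ \cE_\ft\Big]\longrightarrow|G|^{-k}.
\]
\end{prop}

\begin{proof}
Fix a copy $(\Gamma,S)$ of $\ft$. Let $\psi(f)$ indicate that the words $w$ take the values $g$ when $\ell_{xy}$ is replaced by $f(o,x)f(x,y)f(y,o)$. For uniform $f$ these substituted values are independent and uniform, so $\E_f\psi=q^{-k}$ by Lemma \ref{lem:piece}. On $\cE_{\Gamma,S}$ we have $|T_\Gamma|=m-s$, and each homomorphism comes from a fraction $q^{s-m}$ of all cochains. The count in the proposition therefore equals
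\begin{equation}\label{as.cochains}
\E_f\Big[\psi(f)\1(\text{$f$ is flat on $T_\Gamma$ and $\varphi_f$ is onto})\prod_{\tau\in T_\Gamma}(1+\xi_\tau(f))\Big].
\end{equation}

\emph{Step 1: on $\cE_{\Gamma,S}$, a regular $f$ that is flat on $T_\Gamma$ is quasirandom exactly when $\varphi_f$ is onto.}
Suppose the image $H$ of $\varphi_f$ is proper. Then $f$ is equivalent to a cochain with values in $H$ outside $\Gamma$. Testing against the indicator of $[n]\times H$ gives $\|\widehat A_f\|_\op\ge n/2-o(1)$, so $f$ is not quasirandom.

Conversely, suppose $f$ is not quasirandom. Take $H$ and $f'$ from Proposition \ref{prop:reg}(b), and form a pattern with support $\Gamma'=\Gamma\cup\{xy:f'(x,y)\notin H\}$. At each hub $x$, partition the neighbors $y$ according to the coset $f'(x,y)H$. If there are hubs, declare the triangles of $S$ exceptional. By \eqref{scales}, the bounds in the definition of a pattern hold.

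Every triangle of $S$ has at least two edges in $\Gamma'$, so it is permitted. For $xyz\in T_\Gamma$, flatness shows that $f'(x,y)H=f'(x,z)H$ exactly when $f'(y,z)\in H$. This gives (P1) and (P2). So $T$ respects the pattern, and $\Gamma'\subseteq\Gamma$ by the definition of $\cE_{\Gamma,S}$. Thus $\varphi_{f'}$ has its image in $H$, and $\varphi_f$ is not onto.

Let $X=X_{\Gamma,S}$ be as in Proposition \ref{prop:count}. By Step 1 and Proposition \ref{prop:reg}(a), replacing \eqref{as.cochains} by $X$ on $\cE_{\Gamma,S}$ changes its expectation by at most $e^{-n}$. There are $O(n^s)$ copies of $\ft$, and $\pr(\cE_\ft)\to p_\ft>0$. It remains to show that
\begin{equation}\label{marked.goal}
\sum_{(\Gamma,S)}\E\big[\1(\cE_{\Gamma,S})(X_{\Gamma,S}-q^{-k})\big]\longrightarrow0 .
\end{equation}

\emph{Step 2: the error terms $Z_\Gamma$.}
Let $Z$ be the maximum of $Z_\Gamma$ over the occurring copies of $\ft$, or zero if there are none. The union of two sets counted in $Z_\Gamma$ has at most $2M\le n^{1.98}$ triangles, and its free edges lie inside $V$. A set $S'$ is such a union in at most $3^{|S'|}$ ways. A hypertree contains no boundary of a tetrahedron. So \eqref{inclusion} and Lemma \ref{lem:cores} give
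\begin{equation}\label{Zsmall}
\E Z^2\le\sum_{(\Gamma,S)}(3/n)^s\sum_{S'}(9q^2/n)^{|S'|}=o(1).
\end{equation}

\emph{Step 3: inclusion--exclusion.}
Fix $L\ge s$. Let $I_{\Gamma,S}$ indicate that $(\Gamma,S)$ occurs, and write $\operatorname{comp}$ for the number of components of a graph. Define the tame variables
\[
\Psi:=I_{\Gamma,S}\sum_{\Gamma'\supseteq\Gamma,\ |\Gamma'|\le L}(-1)^{\operatorname{comp}(\Gamma')-\operatorname{comp}(\Gamma)}\1(\Gamma'\text{ is a stopping set}),\qquad
\Phi:=2I_{\Gamma,S}NN_L' .
\]
We always have $|\Psi|\le I_{\Gamma,S}N$. By Lemma \ref{lem:good}, $\Psi=\1(\cE_{\Gamma,S})$ on $\cG_L$. Hence $|\Psi-\1(\cE_{\Gamma,S})|\le\Phi$ everywhere. Since $X\ge0$, two applications of Proposition \ref{prop:count} give
\begin{align*}
\big|\E[\1(\cE_{\Gamma,S})(X-q^{-k})]\big|&\le\big|\E[\Psi(X-q^{-k})]\big|+\E[\Phi(X+1)]\\
&\le\E[|\Psi|Z]+\E[\Phi(2+Z)]+2e^{-n}.
\end{align*}
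Sum over copies, using $\sum I_{\Gamma,S}\le N$ and $N_L'\le N\1(\cG_L^c)$. The sum in \eqref{marked.goal} has modulus at most
\[
\E[N^2Z]+2\E\big[N^3(2+Z)\1(\cG_L^c)\big]+o(1).
\]
By H\"older's inequality, Proposition \ref{prop:patterns} and \eqref{Zsmall}, this is at most $C\pr(\cG_L^c)^{1/4}+o(1)$, with $C$ independent of $L$. Let $n\to\infty$ and then $L\to\infty$, and use \eqref{good}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $\cC$, a group $F$ of level $\cC$, and $g\in F^k$. Define measures on isomorphism classes of groups of level $\cC$ by
\begin{align*}
\nu_n(Y)&:=|F|^k\,\E\Big[\1\big((\pi')^\cC\cong Y\big)\,\big|\{\varphi\in\Sur(\pi',F):\varphi(w)=g\}\big|\ \Big|\ \cE_\ft\Big],\\
\nu_F(Y)&:=|\Sur(Y,F)|\,\pr(\Pi_0^\cC\cong Y).
\end{align*}
Let $G$ have level $\cC$, and let $\sigma(F,G)$ be the number of subgroups $E\le F\times G$ that project onto both factors. A pair of surjections onto $F$ and $G$ is the same as a surjection onto one such $E$. The tuple $g$ has $(|E|/|F|)^k$ lifts to $E^k$. So Proposition \ref{prop:marked} and \eqref{LW} give
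\begin{equation}\label{tilted}
\sum_Y\nu_n(Y)|\Sur(Y,G)|\longrightarrow\sigma(F,G)=\sum_Y\nu_F(Y)|\Sur(Y,G)| .
\end{equation}
By Goursat's lemma, $E$ is determined by a normal subgroup $F_0$ of $F$ and a surjection $G\to F/F_0$. Since $G$ is generated by at most $\log_2|G|$ elements,
\begin{equation}\label{poly}
\sigma(F,G)\le2^{|F|}|G|^{\log_2|F|}.
\end{equation}
Taking $G$ trivial shows that $\nu_F$ is a probability measure and that the mass of $\nu_n$ tends to one. After normalizing $\nu_n$, Theorem \ref{thm:moments} gives
\[
\nu_n(F)\longrightarrow\nu_F(F)=|\Aut F|\,\pr(\Pi_0^\cC\cong F).
\]

When $(\pi')^\cC\cong F$, choose an isomorphism $\varphi$ between them uniformly at random. The last limit says that
\[
\pr\big((\pi')^\cC\cong F,\ \varphi(w)=g\ \big|\ \cE_\ft\big)\longrightarrow|F|^{-k}\,\pr(\Pi_0^\cC\cong F).
\]
These limits sum to one over $(F,g)$, so the convergence holds in total variation. On the event displayed, Lemma \ref{lem:piece} gives $\pi_1(T)^\cC\cong F[\sqrt g\,]^\cC$, because every homomorphism from $\pi'$ to a group of level $\cC$ factors through $(\pi')^\cC$. Thus, conditionally on $\cE_\ft$, the group $\pi_1(T)^\cC$ converges in law to $\Pi_k^\cC$. By Proposition \ref{prop:Poisson} the limits $p_\ft$ sum to one, and summing over $\ft$ proves the theorem.
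\qed

\subsection{Proof of Theorem \ref{thm:H1}}
Let $a=|B|\prod_{p\in P}p$ and $\cC=\{\Z/a\}$. Then $\pi_1(T)^\cC=H_1(T)\otimes\Z/a$, and this is isomorphic to $B$ exactly when $H_1(T)_P\cong B$. The group $F=(\Z/2)^k$ has level $\cC$, since $2\in P$.

Let $G$ have level $\cC$, and classify the surjections $\Pi_k\to G$ by the image $H$ of $\Pi_0$. By \eqref{LW} and Goursat's lemma,
\begin{align*}
\E|\Sur(\Pi_k,G)|&=\sum_{H\le G}|H|^{-k}\big|\{t\in G^k:\ 2t_i\in H\text{ for all }i,\ H+\langle t_1,\dots,t_k\rangle=G\}\big|\\
&=\sum_{H\le G}|\Sur(F,G/H)|=\sigma(F,G).
\end{align*}
By \eqref{tilted}, these are the moments of $\nu_F$. In view of \eqref{poly}, Theorem \ref{thm:moments} applied to a constant sequence shows that $\Pi_k^\cC$ has law $\nu_F$. Thus
\[
\pr(\Pi_k^\cC\cong B)=|\Sur(B,(\Z/2)^k)|\,\pr(\Pi_0^\cC\cong B),\qquad |\Sur(B,(\Z/2)^k)|=\prod_{i=0}^{k-1}(2^d-2^i).
\]

The group $\Pi_0^\cC$ is the limit in law of the cokernel of a uniform square matrix over $\Z/a$. By Friedman and Washington \cite{FW89},
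\[
\pr(\Pi_0^\cC\cong B)=\frac1{|\Aut B|}\prod_{p\in P}\prod_{i\ge1}(1-p^{-i}).
\]
Theorem \ref{thm:main} now gives the stated formula. Under this Cohen--Lenstra law on $B$, the mean of $|\Sur(B,(\Z/2)^k)|$ is one for every $k$, by \eqref{LW}. Hence the limits sum to one, which gives tightness. The formula is a product of factors depending on the individual Sylow subgroups of $B$, which gives independence.
\qed

\end{document}
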